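\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nm}[1]{\lVert #1 \rVert}
\newcommand{\ip}[1]{\langle #1 \rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SU}{SU}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title[Automatic continuity for $\mathrm{II}_1$ factors]{Automatic continuity for actions of unitary groups of $\mathrm{II}_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $M$ is any $\mathrm{II}_1$ factor, then every action of the unitary group of $M$ by affine isometries on a separable, uniformly convex Banach space is continuous. In particular, so is every unitary representation of this group on a separable Hilbert space.
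\end{abstract}

\maketitle

\section{Introduction}
The representation theory of an infinite-dimensional group is normally developed under a continuity assumption, and one would like to know whether anything is lost by making it. For some Polish groups nothing is: all their homomorphisms to separable groups are continuous. This is the \emph{automatic continuity property}. It holds for groups with ample generics (Kechris--Rosendal~\cite{KR}), for various homeomorphism groups (Rosendal--Solecki~\cite{RS}), for ergodic full groups (Kittrell--Tsankov~\cite{KT}), for the automorphism group of a standard probability space (Ben~Yaacov--Berenstein--Melleray~\cite{BBM}), and for the isometry group of the Urysohn space (Sabok~\cite{Sa}). Tsankov~\cite{Ts} established it for the unitary group of an infinite-dimensional, separable Hilbert space. He deduced that the classification of Kirillov and Olshanski accounts for every representation of the abstract unitary group on a separable Hilbert space.

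The next case to consider is the unitary group $U(M)$ of a $\mathrm{II}_1$ factor $M$, with the strong operator topology. The closest earlier result is due to Dowerk and Thom~\cite{DT}, who proved that homomorphisms from the projective unitary group of $M$ to Polish groups with a compatible bi-invariant metric are continuous. Their method depends on the invariance of the metric, so it does not reach general unitary representations. Some restriction on the target is unavoidable. As we explain in the remark below, recent work of Huang, Kudaybergenov, Sukochev, and Yan~\cite{HKSY} implies that $U(M)$ does not have the automatic continuity property when $M$ is a free group factor.

Our main theorem says that such discontinuities never occur in unitary representations, nor in any uniformly convex geometry. It makes no assumption on the factor.

\begin{theorem} \label{th:main}
Let $M$ be a $\mathrm{II}_1$ factor and let $E$ be a separable, uniformly convex Banach space. Then every action of $U(M)$ on $E$ by affine isometries is continuous.
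\end{theorem}

The first half of the proof applies to arbitrary separable targets. Using diagonal arguments in the tradition of \cite{RS} and \cite{KT}, we show that a homomorphism is uniformly close to the identity on the unitaries whose support has small trace. We also show that it is continuous on each copy of $\SU(n)$ that comes from a matrix subalgebra, and that it is continuous on $U(M)$ if these restrictions are equicontinuous for each $n$. The difficulty is to pass from small supports to equicontinuity. If unitaries with support of trace $1/n$ move a vector by at most $\eps$, the triangle inequality bounds the displacement under $\SU(n)$ only by $n\eps$, and $n$ depends on $\eps$.

The second half removes the factor $n$. We show that averaging a vector over a suitable family of circles of rank at most two makes it continuous under all of $\SU(n)$, with a modulus of continuity that does not depend on the representation (Proposition~\ref{p:smooth}). The regularizing effect of singular averages on compact groups is central to Lafforgue's work on strong property~(T)~\cite{La}. The idea of using uniform convexity to gain a fixed factor at each of many scales comes from the work of Oppenheim~\cite{Op} and de~Laat--de~la~Salle~\cite{LS} on Heisenberg groups. We combine it with a decomposition in the style of van der Corput's lemma.

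Theorem~\ref{th:main} has the following consequences.

\begin{cor} \label{c:main}
Let $M$ be a $\mathrm{II}_1$ factor.
\begin{enumerate}
\item Every uniformly bounded representation of $U(M)$ on a separable, superreflexive Banach space is strongly continuous. This includes all unitary representations on separable Hilbert spaces.
\item If $N$ is a von Neumann algebra with separable predual, then every homomorphism from $U(M)$ to $U(N)$, or to $\Aut(N)$ with its usual Polish topology, is continuous.
\item If $M$ has separable predual, then a positive definite function on $U(M)$ is continuous if and only if its GNS Hilbert space is separable.
\end{enumerate}
\end{cor}

For abelian $N$, part (ii) covers homomorphisms to the groups of measure-preserving and of non-singular transformations of a standard probability space.

The theorem is false for the remaining finite factors, the matrix algebras. By Thomas~\cite{Th} and Kallman~\cite{Ka}, $U(n)$ acts faithfully on a countable set, and the associated permutation representation is discontinuous.

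\begin{remark*}
Let $M$ be the von Neumann algebra of a non-abelian free group of finite rank. Let $\mathcal{A}$ be the $M$-bimodule of operators affiliated with $M \mathbin{\bar\otimes} M^{\mathrm{op}}$, which is a Polish additive group in the measure topology. By \cite{HKSY}, there is a derivation $\partial \colon M \to \mathcal{A}$ that is not inner. By Popa--Vaes~\cite{PV}, it is not continuous from the norm topology to the measure topology. Every self-adjoint element of small norm is the imaginary part of a unitary close to $1$, so $\partial$ is already discontinuous on $U(M)$. Thus $u \mapsto (\partial(u)u^*, u)$ is a discontinuous homomorphism to the Polish group $\mathcal{A} \rtimes U(M)$. As every Polish group embeds in the isometry group of a separable Banach space, the hypothesis of uniform convexity cannot be dropped from Theorem~\ref{th:main}. We do not know whether reflexivity would suffice, and we do not determine which $\mathrm{II}_1$ factors have unitary groups with the full automatic continuity property.
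\end{remark*}

\section{Proofs}
Fix a $\mathrm{II}_1$ factor $M$ with trace $\tau$ and put $G = U(M)$. The topology of $G$ is given by the norm $\nm{x}_2 = \tau(x^*x)^{1/2}$, and $\nm{x}$ denotes the operator norm. For a projection $p \in M$, let
\[
G(p) = \{u \in G : u(1-p) = 1-p\}
\]
be the group of unitaries \emph{supported} by $p$. A \emph{balanced symmetry} is a self-adjoint unitary of trace $0$.

A \emph{length function} is a map $\ell \colon G \to [0, \infty)$ such that $\ell(1) = 0$, $\ell(u^{-1}) = \ell(u)$, and $\ell(uv) \leq \ell(u) + \ell(v)$. It is \emph{separable} if $G$ is separable in the pseudometric $\ell(u^{-1}v)$. For instance, if $G$ acts by isometries on a separable metric space, then $\ell(u) = d(u \cdot x, x)$ is a separable length function for every point $x$. Put
\[
\omega_\ell(\theta) = \sup \{\ell(e^{its}) : |t| \leq \theta, \ s \text{ a balanced symmetry}\}.
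\]
Our first goal is the following theorem, which involves no geometry.

\begin{theorem} \label{th:length}
Let $\ell$ be a separable length function on $G$.
\begin{enumerate}
\item For every $\eps > 0$, there is $\delta > 0$ such that $\ell \leq \eps$ on $G(p)$ whenever $\tau(p) \leq \delta$.
\item If $B \subseteq M$ is a unital $*$-subalgebra isomorphic to $M_n(\C)$, then $\ell$ is continuous on $\SU(B)$.
\item If $\omega_\ell(\theta) \to 0$ as $\theta \to 0$, then $\ell$ is continuous on $G$.
\end{enumerate}
\end{theorem}

For the next four lemmas, fix a set $W \subseteq G$ with $1 \in W = W^{-1}$, and elements $g_1, g_2, \ldots$ such that $G = \bigcup_n g_nW$. Every set $\{\ell \leq \eps\}$, with $\ell$ a separable length function and $\eps > 0$, has this form. Note that $x^{-1}y \in W^2$ whenever $x$ and $y$ lie in the same $g_nW$.

We use Broise's theorem~\cite{Br} in the form given in \cite[Section~3]{DT}: \emph{every unitary in a $\mathrm{II}_1$ factor is a product of $32$ balanced symmetries.} The first two lemmas adapt the argument of \cite{KT} for full groups.

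\begin{lemma} \label{l:corner}
There is a projection $q \neq 0$ with $G(q) \subseteq W^{192}$.
\end{lemma}
\begin{proof}
Let $p_1, p_2, \ldots$ be non-zero, pairwise orthogonal projections with sum $1$. We claim that for some $n$, every unitary of $p_nMp_n$ has the form $xp_n$, where $x \in g_nW$ commutes with $p_n$. Otherwise, choose a counterexample $v_n$ for each $n$; the unitary $\sum_n v_n$ then lies in no $g_nW$. Fix such an $n$ and write $p = p_n$. Taking quotients, we see that every unitary of $pMp$ has the form $xp$, where $x \in W^2$ commutes with $p$.

Choose an increasing family of projections $e_t \leq p$, for $0 \leq t \leq \tau(p)/2$, with $\tau(e_t) = t$. There are $t < t'$ such that $1 - 2e_t$ and $1 - 2e_{t'}$ lie in the same $g_mW$. Hence $1 - 2f \in W^2$, where $f = e_{t'} - e_t$. By the first paragraph, $1 - 2f' \in W^6$ for every projection $f' \leq p$ with $\tau(f') = \tau(f)$. Now take $q \leq p$ with $\tau(q) = 2\tau(f)$. By Broise's theorem applied to $qMq$, each element of $G(q)$ is a product of $32$ such elements $1 - 2f'$.
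\end{proof}

\begin{lemma} \label{l:small}
There is $\delta > 0$ such that $G(p) \subseteq W^{194}$ whenever $\tau(p) \leq \delta$.
\end{lemma}
\begin{proof}
Let $q$ be given by Lemma~\ref{l:corner}. If the conclusion fails, there are projections $p_n$ with $\tau(p_n) \leq 2^{-n}\tau(q)$ and $G(p_n) \not\subseteq W^{194}$. The projection $e = \bigvee_n g_np_ng_n^*$ has trace at most $\tau(q)$, so $v^*ev \leq q$ for some $v \in G$. Write $v = g_nw$ with $w \in W$. Then $w^*p_nw = v^*g_np_ng_n^*v \leq q$, and therefore $G(p_n) \subseteq wG(q)w^* \subseteq W^{194}$, a contradiction.
\end{proof}

To treat matrix subalgebras, we diagonalize along a decreasing chain of subgroups.

\begin{lemma} \label{l:chain}
Let $G_1 \supseteq G_2 \supseteq \cdots$ be norm closed subgroups of $G$ and put $O_j = \{a \in G_j : \nm{a - 1} < 2^{-j}\}$. Then $O_j \subseteq W^2G_{j+1}$ for some $j$.
\end{lemma}
\begin{proof}
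Suppose first that there are $j$ and $x \in G$ with the following property: for every $a \in O_j$, there is $c_a \in G_{j+1}$ with $xac_a \in g_jW$. Then $c_1^{-1}ac_a \in W^2$ for all $a \in O_j$. Given $b \in O_j$, apply this to $a = c_1bc_1^{-1}$, which is again in $O_j$. We get $bc_1^{-1}c_a \in W^2$, so $b \in W^2G_{j+1}$, as required.

If there are no such $j$ and $x$, we can choose $a_j \in O_j$ recursively so that the coset $a_1 \cdots a_jG_{j+1}$ is disjoint from $g_jW$. The products $a_1 \cdots a_j$ converge in norm. Their limit belongs to all of these cosets and hence to no $g_jW$, which is impossible.
\end{proof}

\begin{lemma} \label{l:matrix}
Let $B \subseteq M$ be a unital copy of $M_n(\C)$. Then $W^{48n^2}$ contains a neighborhood of $1$ in $\SU(B)$.
\end{lemma}
\begin{proof}
Choose pairwise commuting unital copies $C_1, C_2, \ldots$ of $M_2(\C)$ in the $\mathrm{II}_1$ factor $B' \cap M$. Let $G_j$ be the group of unitaries of $M$ that commute with $C_1, \ldots, C_{j-1}$, and let $j$ be given by Lemma~\ref{l:chain}. The algebra generated by $B$ and $C_j$ is a copy of $M_{2n}(\C)$. Denote its special unitary group by $L$, so that $\SU(B) \subseteq L \subseteq G_j$, and let $\mathfrak{l}$ be the Lie algebra of $L$.

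Some $g_mW$ contains infinitely many elements of $\SU(C_j)$, so there is a non-scalar $t \in \SU(C_j) \cap W^2$. As $t$ commutes with $G_{j+1}$, we have
\[
\mathcal{C} := \{ata^{-1} : a \in O_j \cap L\} \subseteq W^6.
\]
If $Z \in \mathfrak{l}$ commutes with $\mathcal{C}$, then by analyticity it commutes with the whole conjugacy class of $t$ in $L$. That class generates $L$, so $Z = 0$. Hence there are $t_1, \ldots, t_r \in \mathcal{C}$, with $r \leq \dim L < 4n^2$, such that the orthogonal maps $\Ad(t_i)$ have no common non-zero fixed vector in $\mathfrak{l}$. Equivalently, $\sum_i (1 - \Ad(t_i))\mathfrak{l} = \mathfrak{l}$. This says that the map
\[
L^r \to L, \qquad (b_1, \ldots, b_r) \mapsto \prod_{i=1}^r (b_it_ib_i^{-1})\,t_i^{-1},
\]
is a submersion at $(1, \ldots, 1)$. For $b_i$ close to $1$, we have $b_it_ib_i^{-1} \in \mathcal{C}$. So $W^{12r}$ contains a neighborhood of $1$ in $L$.
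\end{proof}

\begin{lemma} \label{l:paired}
Suppose that $M = M_2(N)$ and $u = \diag(w, w^*)$, where $w \in U(N)$. If $2\nm{w - 1} \leq \theta \leq 1$, then $u = e^{i\theta s_1}e^{i\theta s_2}$ for some balanced symmetries $s_1, s_2 \in M$.
\end{lemma}
\begin{proof}
Write $w = e^{ih}$, where $h = h^*$ and $\nm{h} \leq \theta$. The balanced symmetries of $M_2(\C)$ form a sphere. As $\sigma_1$ and $\sigma_2$ range over it, the normalized trace of $e^{i\theta\sigma_1}e^{i\theta\sigma_2} \in \SU(2)$ takes the values $1$ and $\cos 2\theta$, and hence all values in between. Elements of $\SU(2)$ with the same trace are conjugate. So for each $|t| \leq \theta$, there are balanced symmetries $\sigma_1(t), \sigma_2(t) \in M_2(\C)$ with
\[
e^{i\theta\sigma_1(t)}e^{i\theta\sigma_2(t)} = \diag(e^{it}, e^{-it}).
\]
The set of solutions $(t, \sigma_1, \sigma_2)$ is compact, so we can choose $\sigma_1$ and $\sigma_2$ to be Borel in $t$. Define $s_k = \sigma_k(h) \in M_2(N)$ by applying the Borel functional calculus to each entry.
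\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:length}]
A length function is continuous as soon as it is continuous at $1$. The exponents in Lemmas~\ref{l:small} and~\ref{l:matrix} do not depend on $W$, so (i) and (ii) follow by applying these lemmas to small balls of $\ell$.

For (iii), let $\eps > 0$. By (i), there is an even $n \geq 4$ such that $\ell \leq \eps$ on $G(p)$ whenever $\tau(p) \leq 1/n$. Choose $\eta > 0$ with $2n\eta \leq 1$ and $\omega_\ell(2n\eta) \leq \eps$.

Suppose first that $\nm{u - 1} \leq \eta$. A maximal abelian $*$-subalgebra containing $u$ is diffuse, so it contains $n$ orthogonal projections of trace $1/n$. We may therefore write $M = M_n(N)$ and $u = \diag(u_1, \ldots, u_n)$. Put $v_1 = u_1$, and for $k \geq 2$ let $v_k = v_{k-1}u_k$ if $k$ is even and $v_k = u_kv_{k-1}$ if $k$ is odd. Then $\nm{v_k - 1} \leq n\eta$. Let
\begin{align*}
x &= \diag(v_1, v_1^*, v_3, v_3^*, \ldots, v_{n-1}, v_{n-1}^*), \\
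y &= \diag(1, v_2, v_2^*, \ldots, v_{n-2}, v_{n-2}^*, 1).
\end{align*}
The first $n - 1$ diagonal entries of $xy$ and $u$ agree, so $(xy)^{-1}u$ is supported by a projection of trace $1/n$. After a permutation of the coordinates, Lemma~\ref{l:paired} applies to each of $x$ and $y$, with $\theta = 2n\eta$. Thus $\ell(u) \leq 4\omega_\ell(2n\eta) + \eps \leq 5\eps$.

Now suppose only that $\nm{u - 1}_2^2 \leq \eta^2/n$. The spectral projection $p$ of $u$ for the set $\{z : |z - 1| > \eta\}$ has trace at most $1/n$. As $u$ is the product of an element of $G(p)$ and a unitary within norm distance $\eta$ of $1$, we obtain $\ell(u) \leq 6\eps$.
\end{proof}

For a conjugation-invariant $\ell$, the hypothesis of (iii) follows at once from (ii), and we recover the continuity theorem of \cite{DT}. In our setting, the hypothesis will come from the next result, which concerns only a compact group.

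Fix $n \geq 2$, let $K = \SU(n)$, and equip its Lie algebra $\kk$ with an $\Ad$-invariant inner product. Also fix a polynomial curve $Y \colon [0,1] \to \kk$ whose values span $\kk$, and a separable, uniformly convex Banach space $E$, which we regard as a real space.

\begin{prop} \label{p:smooth}
For every $\eps > 0$, there is a neighborhood $V$ of $1$ in $K$ with the following property. Let $\pi$ be a strongly continuous representation of $K$ by linear isometries of $E$. Let $(y_t)_{t \in [0,1]}$ be a measurable family in the unit ball of $E$ such that $y_t$ is fixed by $\pi(\exp(\R Y(t)))$ for every $t$. Then $y = \int_0^1 y_t \, dt$ satisfies
\[
\nm{\pi(k)y - y} \leq \eps \quad \text{for all } k \in V.
\]
\end{prop}

We will cut $y$ into frequency bands and show that their norms decay polynomially. Below, $\Lambda$ is a large parameter. The letters $C$ and $c$ stand for positive constants that may change from line to line. These constants, and the meaning of ``large'', depend only on $K$, $Y$, and $E$, and never on $\pi$ or $(y_t)$.

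Let $d$ be the degree of $Y$. By Taylor's formula, $Y(t), Y'(t), \ldots, Y^{(d)}(t)$ span $\kk$ for each $t$. So there is $A \geq 1$ such that for all $t \in [0,1]$, $\xi \in \kk$, and $j \geq 0$,
\begin{equation} \label{eq:A}
|Y^{(j)}(t)| \leq A \quad \text{and} \quad \max_{0 \leq i \leq d} |\ip{\xi, Y^{(i)}(t)}| \geq |\xi|/A.
\end{equation}

For a finite signed measure $m$ on $\kk$, put
\[
\widehat m(\xi) = \int e^{i\ip{\xi, a}} \, dm(a) \quad \text{and} \quad [m] = \int \pi(\exp a) \, dm(a).
\]
The norm of the operator $[m]$ is at most the total variation of $m$. We identify integrable functions with measures. Fix an even smooth function $\chi \colon \R \to [0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. Write $\chi(x) = \int e^{isx}f(s) \, ds$, where $f$ is a real Schwartz function, and let $C_0 = \nm{f}_1$.

For $Z \in \kk$ and $\lambda > 0$, let $m(Z, \lambda)$ be the image of $f(s)\,ds$ under $s \mapsto sZ/\lambda$. Its Fourier transform is $\chi(\ip{\xi, Z}/\lambda)$. The operator
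\[
P(Z, \lambda) = [m(Z, \lambda)]
\]
has norm at most $C_0$ and fixes every vector fixed by $\pi(\exp(\R Z))$.

Let $\phi_\Lambda$ be the radial Schwartz function on $\kk$ with Fourier transform $\chi(|\xi|/\Lambda)$. Put $\psi_\Lambda = \phi_{2\Lambda} - \phi_\Lambda$, $S_\Lambda = [\phi_\Lambda]$, and $D_\Lambda = [\psi_\Lambda]$. These operators are uniformly bounded, and they commute with $\pi(K)$ because $\phi_\Lambda$ is $\Ad$-invariant. Moreover, $S_\Lambda \to 1$ strongly as $\Lambda \to \infty$, and $\widehat\psi_\Lambda$ is supported in the shell $\Lambda \leq |\xi| \leq 4\Lambda$.

Call an expression
\[
P(Z_1, \lambda_1) \cdots P(Z_p, \lambda_p) D_\Lambda
\]
an \emph{admissible product} if $0 \leq p \leq d + 2$, $|Z_i| \leq A$, and $\lambda_i \geq \Lambda^{9/10}$ for all $i$. Its \emph{symbol} is the function $\widehat\psi_\Lambda(\xi) \prod_i \chi(\ip{\xi, Z_i}/\lambda_i)$. We extend symbols linearly to signed sums of admissible products. The next lemma says that at these scales, we may compute as if $K$ were abelian.

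\begin{lemma} \label{l:symbol}
If a signed sum of at most four admissible products has symbol zero, then its norm is at most $C\Lambda^{-1/2}$.
\end{lemma}
\begin{proof}
The symbol of an admissible product is the Fourier transform of the convolution $m_1 * \cdots * m_p * \psi_\Lambda$ on $\kk$, where $m_i = m(Z_i, \lambda_i)$. So it suffices to prove that
\begin{equation} \label{eq:conv}
\big\lVert [m_1] \cdots [m_p][\psi_\Lambda] - [m_1 * \cdots * m_p * \psi_\Lambda] \big\rVert \leq C\Lambda^{-1/2}.
\end{equation}

Let $r = \Lambda^{-4/5}$ and let $\mathcal{B}$ be the ball of radius $r$ around $0$ in $\kk$. By the decay of Schwartz functions, each of the measures $m_i$ and $\psi_\Lambda$ has total variation at most $C\Lambda^{-1}$ outside $\frac12 \mathcal{B}$. Fix $a_1, \ldots, a_p \in \mathcal{B}$ and let $a = \sum_i a_i$. By the Baker--Campbell--Hausdorff formula, for $b \in \mathcal{B}$ we have
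\[
\exp(a_1) \cdots \exp(a_p)\exp(b) = \exp(a + \Phi(b)),
\]
where $|\Phi(b) - b| \leq Cr^2$ and $\nm{\Phi'(b) - 1} \leq Cr$. In particular, $\Phi$ is a diffeomorphism from $\mathcal{B}$ onto a set containing $\frac12 \mathcal{B}$.

The function $\psi_\Lambda$ is the $L^1$-normalized dilate of a fixed Schwartz function to the scale $1/\Lambda$, and $r^2$ is much smaller than $1/\Lambda$. Therefore
\[
\int_{\mathcal{B}} \big| \psi_\Lambda(b) - \psi_\Lambda(\Phi(b)) \det \Phi'(b) \big| \, db \leq C(\Lambda r^2 + r) \leq C\Lambda^{-1/2}.
\]
Changing variables, we find that
\[
\pi(\exp(a_1) \cdots \exp(a_p))\,[\psi_\Lambda] \quad \text{and} \quad \int \pi(\exp(a + b))\,\psi_\Lambda(b) \, db
\]
differ in norm by at most $C\Lambda^{-1/2}$. Integrating over $a_1, \ldots, a_p$ gives \eqref{eq:conv}.
\end{proof}

\begin{lemma} \label{l:decay}
There is $\alpha > 0$, depending only on $K$, $Y$, and $E$, such that $\nm{D_\Lambda y} \leq C\Lambda^{-\alpha}$ for all large $\Lambda$.
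\end{lemma}
\begin{proof}
Let $\kappa = 3^{-d}/10$, and for $0 \leq j \leq d$ put
\[
\lambda_j = \Lambda^{1 - 3^{d-j}\kappa}, \qquad P_j(t) = P(Y^{(j)}(t), \lambda_j).
\]
Then $\Lambda^{9/10} = \lambda_0 < \cdots < \lambda_d = \Lambda^{1 - \kappa}$ and $\lambda_{j-1}/\Lambda = (\lambda_j/\Lambda)^3$. We write $q_\xi(t) = \ip{\xi, Y(t)}$.

We first split $D_\Lambda y_t$ according to the first derivative of $q_\xi$ that is large at $t$. As $P_0(t)y_t = y_t$, we have
\[
D_\Lambda y_t = \sum_{j=1}^d (1 - P_j(t))P_{j-1}(t) \cdots P_0(t)D_\Lambda y_t + P_d(t) \cdots P_0(t)D_\Lambda y_t.
\]
By \eqref{eq:A}, if $|\xi| \geq \Lambda$, then $|q_\xi^{(j)}(t)| \geq \Lambda/A \geq 2\lambda_j$ for some $j$. So the operator in the last term has symbol zero. Next, write
\[
1 - P_j(t) = \sum_\sigma Q_{j,\sigma}(t) + \big(1 - P(Y^{(j)}(t), \sigma^*)\big).
\]
Here $\sigma$ runs through the terms of the sequence $\lambda_j, 2\lambda_j, 4\lambda_j, \ldots$ that are less than $4A\Lambda$, the number $\sigma^*$ is the next term, and
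\[
Q_{j,\sigma}(t) = P(Y^{(j)}(t), 2\sigma) - P(Y^{(j)}(t), \sigma).
\]
Since $|q_\xi^{(j)}(t)| \leq 4A\Lambda$ when $|\xi| \leq 4\Lambda$, the summand involving $\sigma^*$ also contributes an operator with symbol zero. By Lemma~\ref{l:symbol}, up to an error of norm at most $C\Lambda^{-1/2}$, the vector $D_\Lambda y_t$ is thus the sum of the vectors
\begin{equation} \label{eq:z}
z_t = Q_{j,\sigma}(t)P_{j-1}(t) \cdots P_0(t)D_\Lambda y_t
\end{equation}
over at most $C\log\Lambda$ pairs $(j, \sigma)$. It is enough to fix one such pair and prove that $\nm{\int_0^1 z_t \, dt} \leq C\Lambda^{-c}$.

We have $\nm{z_t} \leq C$, and the symbol of the operator in \eqref{eq:z} is supported in
\[
\Omega_t = \big\{\xi : |\xi| \leq 4\Lambda, \ \ |q_\xi^{(j-1)}(t)| \leq 2\lambda_{j-1}, \ \ \sigma \leq |q_\xi^{(j)}(t)| \leq 4\sigma \big\}.
\]
Put $\beta = \lambda_j/\Lambda$. Then $\beta \leq \Lambda^{-\kappa}$, $\Lambda \leq \sigma/\beta$, and $\lambda_{j-1} \leq \beta^2\sigma$. Consider a scale
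\begin{equation} \label{eq:range}
\beta^{7/4} \leq \rho \leq \beta^{5/4}
\end{equation}
and an interval $[t_0, t_0 + 12\rho] \subseteq [0,1]$. If $t = t_0 + h$ lies in this interval and $\xi \in \Omega_t$, then Taylor's formula at $t$ gives
\[
\big| q_\xi^{(j-1)}(t_0) + hq_\xi^{(j)}(t) \big| \leq 2\lambda_{j-1} + 2A\Lambda h^2 \leq (2 + 288A)\beta^{1/4}\sigma\rho \leq \sigma\rho.
\]
Consequently, $|q_\xi^{(j-1)}(t_0)| \leq 5\sigma\rho$ if $h \leq \rho$, whereas $|q_\xi^{(j-1)}(t_0)| \geq 10\sigma\rho$ if $h \geq 11\rho$. Let
\[
T = P(Y^{(j-1)}(t_0), 5\sigma\rho).
\]
This operator may appear in admissible products, as $\sigma\rho \geq \beta^3\Lambda = \lambda_{j-1}$. The corresponding factor of the symbol equals $1$ on $\Omega_t$ in the first case and $0$ in the second. By Lemma~\ref{l:symbol},
\begin{align*}
\nm{Tz_t - z_t} &\leq C\Lambda^{-1/2} \quad \text{for } t \in I := [t_0, t_0 + \rho], \\
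\nm{Tz_t} &\leq C\Lambda^{-1/2} \quad \text{for } t \in I' := [t_0 + 11\rho, t_0 + 12\rho].
\end{align*}
Denote by $z_J$ the mean of $z_t$ over an interval $J$. As $\nm{T} \leq C_0$, we conclude that
\begin{equation} \label{eq:sep}
\nm{z_I} \leq C_0\nm{z_I - z_{I'}} + C\Lambda^{-1/2}.
\end{equation}

We now use uniform convexity at each scale. Divide $[0,1]$ into $12^k$ equal intervals and let $N_k$ be the maximum of $\nm{z_J}$ over these intervals. Then $N_0 \leq N_1 \leq \cdots \leq C$, and we have to bound $N_0$. We may assume that $N_0 \geq \Lambda^{-1/4}$.

Suppose that $\rho = 12^{-k}$ satisfies \eqref{eq:range}. Let $J$ be an interval of level $k - 1$, and let $I$ and $I'$ be the first and the last of its twelve subintervals of level $k$. If $\nm{z_I} \leq N_k/2$, then $\nm{z_I + z_{I'}} \leq \frac32 N_k$. Otherwise, \eqref{eq:sep} gives $\nm{z_I - z_{I'}} \geq N_k/(4C_0)$. By uniform convexity, in both cases
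\[
\nm{z_I + z_{I'}} \leq (2 - c_1)N_k,
\]
where $c_1 \in (0, 1/2]$ depends only on $E$ and $C_0$. Averaging over all twelve subintervals yields $N_{k-1} \leq (1 - c_1/12)N_k$. There are at least $(\kappa/2)\log_{12}\Lambda - 1$ values of $k$ for which $12^{-k}$ satisfies \eqref{eq:range}. Hence $N_0 \leq C\Lambda^{-c}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:smooth}]
We have $y - S_\Lambda y = \sum_{i \geq 0} D_{2^i\Lambda}y$. By Lemma~\ref{l:decay}, we can choose $\Lambda$, independently of $\pi$ and $(y_t)$, so that $\nm{y - S_\Lambda y} \leq \eps/3$. The analytic map $\exp \colon \kk \to K$ is a local diffeomorphism outside a null set. So the image of $\phi_\Lambda(a)\,da$ has a density $F \in L^1(K)$, and $S_\Lambda y = \int_K F(g)\pi(g)y \, dg$. It follows that
\[
\nm{\pi(k)y - y} \leq 2\eps/3 + \int_K |F(k^{-1}g) - F(g)| \, dg.
\]
The last integral is at most $\eps/3$ for $k$ in a neighborhood of $1$ that depends only on $F$ and $\eps$.
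\end{proof}

We can now put the two halves together.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Fix $x \in E$ and let $\ell(u) = \nm{u \cdot x - x}$. As the action is isometric, it suffices to show that $\ell$ is continuous. By Theorem~\ref{th:length}(iii), we only need to prove that $\omega_\ell(\theta) \to 0$ as $\theta \to 0$.

Let $\eps > 0$. By Theorem~\ref{th:length}(i), there is an even $n$ such that $\ell \leq \eps$ on $G(p)$ whenever $\tau(p) \leq 2/n$. By interpolation, there is a polynomial curve $v \colon [0,1] \to \C^n$ such that the matrices $v(t)v(t)^*$ span the real vector space of Hermitian matrices. Put
\[
Y(t) = i\big(v(t)v(t)^* - |v(t)|^2e_{11}\big),
\]
where $e_{11}$ is the first diagonal matrix unit. This is a polynomial curve whose values span $\kk = \mathfrak{su}(n)$ and have rank at most $2$. Since $Y(t)$ has trace zero, $\exp(\R Y(t))$ is a circle or the trivial group. Let $V \subseteq K = \SU(n)$ be the neighborhood given by Proposition~\ref{p:smooth} for this curve, with $1/n$ in place of $\eps$.

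Consider any unital $*$-embedding $\iota \colon M_n(\C) \to M$. By Theorem~\ref{th:length}(ii), applied to every point of $E$, the action of $K$ on $E$ through $\iota$ is continuous. Every element of $\iota(K)$ is a product of $n$ unitaries supported by projections of trace $1/n$, so it moves $x$ by at most $n\eps$. The point $\int_K \iota(k) \cdot x \, dk$ is fixed by $K$ and lies within $n\eps$ of $x$. Taking it as the origin, we obtain a strongly continuous representation $\pi$ of $K$ by linear isometries, with $\nm{x} \leq n\eps$.

Let
\[
y_t = \lim_{R \to \infty} \frac1R \int_0^R \pi(\exp(sY(t)))x \, ds
\]
be the average of $x$ over the group $\exp(\R Y(t))$. The family $(y_t)$ is measurable, $y_t$ is fixed by this group, and $\nm{y_t} \leq n\eps$. The image of the group under $\iota$ is supported by a projection of trace at most $2/n$, so $\nm{y_t - x} \leq \eps$. Thus $y = \int_0^1 y_t \, dt$ satisfies $\nm{y - x} \leq \eps$. Proposition~\ref{p:smooth}, applied to the family $(y_t/(n\eps))$, gives $\nm{\pi(k)y - y} \leq \eps$ for $k \in V$. Therefore
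\[
\ell(\iota(k)) \leq 3\eps \quad \text{for all } k \in V,
\]
and $V$ does not depend on $\iota$.

Finally, let $s_0$ be a balanced symmetry in $M_n(\C)$, and choose $\theta > 0$ such that $e^{its_0} \in V$ for $|t| \leq \theta$. Every balanced symmetry of $M$ equals $\iota(s_0)$ for some $\iota$. Hence $\omega_\ell(\theta) \leq 3\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
(i). For a uniformly bounded representation on a superreflexive space, there is an equivalent uniformly convex norm that is invariant \cite[Proposition~2.3]{BFGM}. Theorem~\ref{th:main} applies to this norm.

(ii). Represent $N$ in standard form on the separable Hilbert space $L^2(N)$. Then $U(N)$ is a topological subgroup of $U(L^2(N))$, and so is $\Aut(N)$ through its canonical implementation \cite{Ha}. Now apply (i).

(iii). If the GNS space is separable, the function is a matrix coefficient of a representation that is continuous by (i). Conversely, the GNS representation of a continuous positive definite function is continuous and cyclic. As $U(M)$ is separable, so is its Hilbert space.
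\end{proof}

\end{document}
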